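\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\fsum}[2]{\sideset{}{^{#1}}\sum_{#2}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Cooperations for truncated Brown--Peterson spectra]
{On the cooperation algebras of the truncated Brown--Peterson spectra}
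\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{truncated Brown--Peterson spectra, cooperations, Brown--Gitler modules}
\subjclass[2020]{Primary 55N22, 55P43; Secondary 55T15, 13D02}

\begin{abstract}
We give generators and relations for the ring $\BP{n}_*\BP{m}$ for all $n$
and $m$ and at every prime $p$. Its torsion is simple, the $MU$-based
K\"unneth spectral sequence collapses, and the ring is isomorphic to the
$\mathrm{E}^2$-term exactly when $p$ is odd. For $n\leq m$ we also split
$\BP{n}\wedge\BP{m}$ into finite $\BP{n}$-modules which realize the
Brown--Gitler modules.
\end{abstract}
\maketitle

\section*{Introduction}

This paper determines the multiplicative structure of $E_*F$, and splits
$E\wedge F$, when $E$ and $F$ are truncated Brown--Peterson spectra of
arbitrary height. For the Adams summand $\ell=\BP1$ at an odd prime, Baker and
Richter~\cite{BR} showed that the $MU$-based K\"unneth spectral sequence for
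$\ell_*\ell$ collapses, and described products by means of a Koszul complex.
They use Kane's theorem that the torsion is simple. Kane~\cite{Kane}, following
Mahowald~\cite{Mahowald}, also split $\ell\wedge\ell$ into finite
$\ell$-modules. At height two, Culver~\cite{Culver2,CulverOdd} proved that the
torsion is simple and that the Adams spectral sequence collapses, and he raised
the problem of extending this to $\BP{n}\wedge\BP{m}$. Tatum~\cite{Tatum} then
split the $p$-completion of $\BP2\wedge\BP2$ using Brown--Gitler spectra,
leaving the higher heights open.

Let $E$ and $F$ be any forms of $\BP{n}$ and $\BP{m}$, at any prime. We solve
Culver's problem in Theorem~\ref{thm:torsion}. In Theorem~\ref{thm:ring} we show
that the K\"unneth spectral sequence collapses and that there is an additive
isomorphism
\[
E_*F\cong\Tor^{MU_*}_{*,*}(E_*MU,F_*).
\]
It is multiplicative for odd $p$, whereas for $p=2$ the two rings are not
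isomorphic. Theorem~\ref{thm:presentation} gives a complete presentation of
$E_*F$ in both cases. For $n\leq m$, Theorem~\ref{thm:split} provides a
$p$-local equivalence of $E$-modules
\[
E\wedge F\simeq\bigvee_{j\geq0}E\wedge_{MU}B_m(j).
\]
The $B_m(j)$ are explicit finite $MU$-modules which realize the Brown--Gitler
modules and are independent of the forms. We do not use Brown--Gitler spectra,
whose existence at large heights is an open problem.

The K\"unneth spectral sequence and the Koszul complex are set up as
in~\cite{BR}, and the grading by length is taken from~\cite{Culver2}. Our
description of the torsion parallels Powell's for the $\BP{n}$-cohomology of
elementary abelian groups~\cite{Powell}. For the splitting we solve equations in
a free extension obtained by adjoining roots and then retract linearly, a device
familiar from direct summand arguments in commutative algebra.

Sections~\ref{sec:recoll} and~\ref{sec:kunneth} fix notation and describe the
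Koszul complex. Section~\ref{sec:koszul} contains a vanishing theorem, which we
apply to the torsion in Section~\ref{sec:ass} and to products in
Section~\ref{sec:products}. In Section~\ref{sec:curves} we change variables so
that the relations in $E_*F$ become homogeneous for the Brown--Gitler weight.
The tools are Cartier's relations and the Buchsbaum--Rim complex.
Section~\ref{sec:split} realizes this change of variables by maps of spectra and
ends with a summary.

\section{Recollections on $MU$ and forms of $\BP{n}$}\label{sec:recoll}

Spectra are localized at a prime $p$, which may be $2$, and $H=H\F_p$. Modules
and algebras are meant in the sense of~\cite{EKMM}. Our reference for formal
group laws is~\cite[Appendix~A2]{Ravenel}. Quillen's ring map $BP\to MU$ gives
$MU_*=BP_*[x_j:j\neq p^k-1]$. We use the Araki generators $v_i$ of $BP_*$, with
$v_0=p$, so the universal $p$-typical law $G$ satisfies
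\[
[p]_G(x)=\fsum{G}{i\geq0}v_ix^{p^i}.
\]

A \emph{form of $\BP{n}$} is an associative $MU$-algebra $E$ for which
$\Z_{(p)}[v_1,\ldots,v_n]\to E_*$ is an isomorphism. The quotient of an even
commutative $\mathbb S$-algebra $U$ by a regular sequence admits the structure
of an associative $U$-algebra~\cite{Angeltveit,HW}, so this definition covers
every choice of generators to be killed. We fix $n,m\geq0$, a form $E$ of
$\BP{n}$ and a form $F$ of $\BP{m}$, and put $I=(v_0,\ldots,v_n)\subset E_*$.

Choose the $x_j$ so that they vanish in $F_*$. The kernel of $MU_*\to F_*$ is
then generated by the regular sequence formed by the $x_j$ and elements
$v'_k=v_k-f_k(v_1,\ldots,v_m)$ for $k>m$, with $f_k$ decomposable. Multiplying
the maps $MU/y\to F$, for $y$ in this sequence, identifies $F$ with the smash
product over $MU$ of the $MU/y$. We have
\[
E_*BP=E_*[t_1,t_2,\ldots],\qquad E_*MU=E_*BP[\eta_R(x_j):j\neq p^k-1].
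\]
Set $t_0=1$, and $t_k=0$ for $k<0$. The series
\begin{equation}\label{eq:gamma}
\gamma(x)=\fsum{G}{k\geq0}t_kx^{p^k}
\end{equation}
is a strict isomorphism to $G$ from the law obtained by applying $\eta_R$
to~$G$. Comparing $p$-series gives
$\eta_R(v_k)\equiv\sum_iv_it_{k-i}^{p^i}$ modulo $(v_0,v_1,\ldots)^2$. Hence
the elements $w_k=\eta_R(v'_k)\in E_*BP$ can be written as
\begin{equation}\label{eq:w}
w_k=\sum_{i=0}^nv_ia_{ik},\qquad a_{ik}\equiv t_{k-i}^{p^i}\bmod I.
\end{equation}
We fix homogeneous elements $a_{ik}$ with this property.

The Bockstein associated with $v_i$ is an $MU$-linear derivation
$Q_i\colon H\to\Sigma^{2p^i-1}H$ whose underlying operation is, up to a unit,
the Milnor primitive~\cite{Strickland}. We need two standard properties of it.
\begin{itemize}
\item[(Q1)] For $i\leq n$ the composite of $E\to H$ with $Q_i$ is null as an
$MU$-module map. Indeed, $Q_i$ is a derivation, and it vanishes on each factor
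$MU/y$ of $E$ for degree reasons. So the pairing $H\wedge_{MU}E\to H$ commutes
with $Q_i$.
\item[(Q2)] Let $D$ be a commutative $MU$-algebra with $D_*$ even and free over
$MU_*$, and let $a=\sum v_ia_i+\sum x_ja'_j\in D_*$ be homogeneous. Then
$\pi_*(H\wedge_{MU}D/a)$ is free over $\F_p\otimes_{MU_*}D_*$ on $1$ and the odd
class $\sigma a$ carried by the top cell, and $Q_i(\sigma a)=a_i$. This fixes
the sign of $Q_i$.
\end{itemize}

Apply (Q2) to $D=MU\wedge MU$ and $a=\eta_R(v'_k)$, and let
$\tau_k\in H_{2p^k-1}F$ be the image of $\sigma a$. For a sequence
$S=(k_1,\ldots,k_r)$ of integers greater than $m$ write
$\tau_S=\tau_{k_1}\cdots\tau_{k_r}$ and $|S|=r$. By the description of $F$ as a
smash product, $H_*F$ is free over
\[
P=\F_p[t_1,t_2,\ldots]
\]
on the $\tau_S$ with $S$ strictly increasing. The $Q_i$ are $P$-linear
derivations with
\begin{equation}\label{eq:Qtau}
Q_i\tau_k=t_{k-i}^{p^i}.
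\end{equation}
The map $F\to H$ identifies $H_*F$ with the usual subalgebra of the dual
Steenrod algebra, and $H^*F=\mathcal A/\!/\Lambda(Q_0,\ldots,Q_m)$. For odd $p$
we have $\tau_k^2=0$. For $p=2$ we have $t_k=\zeta_k^2$ and
$\tau_k=\zeta_{k+1}$, so $\tau_k^2=t_{k+1}$.

\section{A Koszul complex for $E_*F$}\label{sec:kunneth}

Since $E\wedge F\simeq(E\wedge MU)\wedge_{MU}F$, there is a K\"unneth spectral
sequence~\cite[IV.4.1]{EKMM}
\begin{equation}\label{eq:KSS}
\mathrm E^2_{*,*}=\Tor^{MU_*}_{*,*}(E_*MU,F_*)\Longrightarrow E_*F.
\end{equation}
Resolve $F_*$ by its Koszul complex and cancel the polynomial generators
$\eta_R(x_j)$. This identifies the algebra $\mathrm E^2$ with the homology of
\[
\cK=E_*BP\otimes\Lambda(\varepsilon_k:k>m),\qquad d\varepsilon_k=w_k.
\]
The zero line is
\[
A=E_*[t_1,t_2,\ldots]/(w_k:k>m).
\]
We have $A/IA=P$, and the edge homomorphism $e\colon A\to E_*F$ is a ring map.

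By~\eqref{eq:w}, $d=\sum v_id_i$, where $d_i$ is the $E_*BP$-linear derivation
with $d_i\varepsilon_k=a_{ik}$. The $d_i$ anticommute and square to zero. Hence
$d_0\cdots d_n(\varepsilon_S)$ is a cycle, and its class is killed by $I$
because
\begin{equation}\label{eq:cramer}
v_i\,d_0\cdots d_n(\varepsilon_S)
=\pm d\bigl(d_0\cdots\widehat{d_i}\cdots d_n(\varepsilon_S)\bigr).
\end{equation}
When $|S|=n+1$ we denote this class by $\delta(S)\in A$. Up to sign it is the
determinant of the matrix $(a_{ik})_{0\leq i\leq n,\,k\in S}$.

\section{Koszul complexes with several differentials}\label{sec:koszul}

Let $M$ be a bounded below graded module over $\Lambda(Q_0,\ldots,Q_n)$, with
$Q_i$ lowering degrees by $2p^i-1$. We call $M$ \emph{admissible} if it has a
second grading $M=\bigoplus_{j\geq0}M_j$, by \emph{length}, such that
\begin{itemize}
\item $M_j$ lies in degrees congruent to $j$ modulo $2$;
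\item each $Q_i$ lowers length by one, and $(M,Q_i)$ is exact at $M_j$ for all
$j>0$.
\end{itemize}
Tensor products of admissible modules are admissible. The module $H_*F$ is
admissible if $P\tau_S$ is given length $|S|$ for strictly increasing $S$.
Indeed, by~\eqref{eq:Qtau}, $(H_*F,Q_i)$ is the Koszul complex of the sequence
$(t_{k-i}^{p^i})_{k>m}$ in $P$, which is regular if $i\leq m$ and contains $1$
if $i>m$.

Let $\cH$ be the cohomology of $\F_p[v_0,\ldots,v_n]\otimes M$ for the
differential $\sum v_iQ_i$, where $|v_i|=2p^i-2$. Write $\cH^s_j$ for its part
of polynomial degree $s$ and length $j$, and put
\[
\cV=Q_0\cdots Q_nM\subset\cH^0,\qquad\cV_j=\cV\cap M_j.
\]

\begin{thm}\label{thm:koszul}
Let $M$ be admissible.
\begin{itemize}
\item[(a)] $\cH^s_j=0$ if $s>0$ and $j>0$.
\item[(b)] For each $0\leq h\leq n$, the kernel of $v_h$ on $\cH$ is $\cV$.
\item[(c)] $\cH^0_j=\cV_j$ if $j>0$.
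\item[(d)] For $j\geq n+1$, the kernel of $Q_0\cdots Q_n$ on $M_j$ is
$\sum_iQ_iM_{j+1}$.
\end{itemize}
\end{thm}
\begin{proof}
For $J\subset\{0,\ldots,n\}$ define $\cH(J)$ and $\cV(J)=Q_JM$ using only the
indices in $J$, where $Q_J=\prod_{i\in J}Q_i$. We prove the corresponding
statements by induction on $|J|$, with the range $j\geq|J|$ in~(d). They are
trivial if $J$ is empty.

For $h\in J$ put $J'=J\smallsetminus\{h\}$. Reduction modulo $v_h$ gives an
exact sequence
\[
\cH^s_{j+1}(J')\xrightarrow{\;Q_h\;}\cH^s_j(J)\xrightarrow{\;v_h\;}
\cH^{s+1}_j(J)\lra\cH^{s+1}_j(J').
\]
By induction the first group is zero for $s>0$ and is $\cV_{j+1}(J')$ for
$s=0$. This proves~(b).

If $s,j>0$, both outer groups vanish, so the middle map is bijective for every
$h\in J$. When $J$ has two distinct elements $h,h'$, we obtain an automorphism
$v_h^{-1}v_{h'}$ of $\cH^s_j(J)$ of non-zero degree. As this space is bounded
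below, it is zero. When $|J|=1$, its vanishing is part of admissibility. This
proves~(a), and (c) follows from (a) and~(b).

Finally, let $x\in M_j$ with $j\geq|J|$ and $Q_Jx=0$. Then $Q_{J'}x$ has
positive length and is killed by $Q_i$ for every $i\in J$. By~(c) it equals
$Q_{J'}Q_hz$ for some $z\in M_{j+1}$. Now apply (d) for $J'$ to $x-Q_hz$.
\end{proof}

\section{Torsion and the Adams spectral sequence}\label{sec:ass}

We call the map $E_*Y\to H_*Y$ induced by $E\to H$ the \emph{reduction}.

\begin{thm}\label{thm:torsion}
Let $Y$ be a connective spectrum of finite type with $H_*Y$ admissible, for
instance $F$ or any finite smash product of forms of truncated Brown--Peterson
spectra.
\begin{itemize}
\item[(a)] The Adams spectral sequence for $E\wedge Y$ collapses at
$\mathrm E_2$.
\item[(b)] The $v_h$-power torsion of $E_*Y$ is the same subgroup $V$ for all
$0\leq h\leq n$. It is killed by $I$, and reduction maps it isomorphically onto
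$\cV=Q_0\cdots Q_nH_*Y$.
\item[(c)] $E\wedge Y\simeq HV\vee C$, where $\pi_*C$ is torsion-free and
concentrated in even degrees.
\end{itemize}
\end{thm}
\begin{proof}
By change of rings the $\mathrm E_2$-term is $\cH$ for $M=H_*Y$, with Adams
filtration $s$. The differentials are $\F_p[v_0,\ldots,v_n]$-linear, and the
edge homomorphism is the reduction. By Theorem~\ref{thm:koszul}, the part in
positive filtration is even and has no $v_0$-torsion, while all odd classes are
killed by $v_0$. So there is no first non-zero differential.

The Adams filtration is separated, since $E_*Y$ is of finite type over
$\Z_{(p)}$. A non-zero element killed by a power of $v_h$ is therefore detected
by a class killed by a power of $v_h$. By Theorem~\ref{thm:koszul}(b) this class
lies in $\cV\subset\cH^0$. Thus reduction embeds the $v_h$-power torsion
in~$\cV$.

The module $H^*Y$ has a free $\Lambda(Q_0,\ldots,Q_n)$-summand on generators
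dual to a basis of $\cV$. So $H^*(E\wedge Y)$ has a free $\mathcal A$-summand on
generators of the same degrees. By Margolis~\cite{Margolis}, a free summand in
the cohomology of a bounded below spectrum of finite type is realized by an
Eilenberg--Mac~Lane wedge summand. Let $V\subset E_*Y$ be the homotopy of this
summand. Counting dimensions shows that $V$ is all of the $p$-power torsion and
maps isomorphically onto $\cV$. An element of $v_hV$ is $p$-torsion with zero
reduction, so it vanishes. Hence $V$ is contained in the $v_h$-power torsion,
and it is all of it by the previous paragraph. The odd homotopy groups are
finite, so they lie in~$V$.
\end{proof}

\section{Products in $E_*F$}\label{sec:products}

From now on $M=H_*F$. Let $V_j\subset V\subset E_*F$ be the subgroup of torsion
elements which reduce into~$\cV_j$.

\begin{thm}\label{thm:ring}
The spectral sequence~\eqref{eq:KSS} collapses at $\mathrm E^2$, and there is an
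isomorphism of $A$-modules
\[
\Theta\colon\Tor^{MU_*}_{*,*}(E_*MU,F_*)\lra
E_*F=e(A)\oplus\bigoplus_{j>0}V_j
\]
which is $e$ on the zero line and maps the $j$-th line onto $V_j$ for $j>0$.
If $p$ is odd, $\Theta$ is a ring isomorphism. If $p=2$, its source and target
are not isomorphic as rings.
\end{thm}
\begin{proof}
Filter $\cK$ by the powers of $I$, and identify $\cK/I\cK$ with $M$ as a
$P$-module by $\varepsilon_S\mapsto\tau_S$ for increasing $S$. The differential
raises filtration by one. By \eqref{eq:w} and~\eqref{eq:Qtau} it induces
$\sum v_iQ_i$ on the associated graded $\F_p[v_0,\ldots,v_n]\otimes M$. In each
degree $\cK$ is finitely generated over $\Z_{(p)}$, and $I^{s+1}\cK=pI^s\cK$ for
large $s$. So we obtain a convergent spectral sequence from $\cH$ to $H_*(\cK)$.

Its differentials lower length and raise filtration. By
Theorem~\ref{thm:koszul} their sources are killed by $v_0$ and their targets
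have no $v_0$-torsion, so they vanish. Therefore reduction modulo $I$ gives
$H_j(\cK)\cong\cV_j$ for $j>0$, and the $I$-adic associated graded of $A$ is
$\cH^*_0$. We define $\Theta$ on $H_j(\cK)$ to be the resulting isomorphism
with~$V_j$.

The map $e$ takes $I^sA$ into Adams filtration $s$. On associated graded modules
its image is the submodule $\cH^*_0\subset\cH$ generated by $P$. The source has
the same finite dimension in each bidegree, so this graded map is injective, and
hence so is $e$. Reduction to $M$ shows that $e(A)$ meets $\bigoplus_{j>0}V_j$
trivially. By Theorem~\ref{thm:koszul}, every class of $\cH$ is represented in
the sum of these two subgroups. In a fixed degree the Adams filtration defines
the $p$-adic topology, so Nakayama's lemma shows that the sum is $E_*F$. Thus
$\Theta$ is bijective.

In~\eqref{eq:KSS} no differential hits the zero line, since $e$ is injective. In
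each total degree the positive lines of $\mathrm E^2$ form a finite group whose
order is that of the cokernel of $e$. This is also the order of the positive
lines of $\mathrm E^\infty$, so all differentials vanish.

The map $\Theta$ commutes with reduction to $M$ and is multiplicative on $A$.
If $x$ or $y$ lies on a positive line, then $\Theta(xy)$ and
$\Theta(x)\Theta(y)$ are torsion elements, so they agree as soon as their
reductions do. The identification $\cK/I\cK\cong M$ is always $P$-linear, and
it is multiplicative for odd $p$. Hence $\Theta$ is $A$-linear, and it is a ring
map for odd~$p$.

By Theorem~\ref{thm:torsion} the ring $E_*F$ embeds in
$(\Q\otimes E_*F)\times H_*F$. For $p=2$ both factors are polynomial rings, so
$E_*F$ has no non-zero nilpotent element. But every element of
$H_1(\cK)\cong\cV_1$ has square zero, and $\cV_1\neq0$. To see the latter, take
$|S|=n+2$ with large and widely spaced entries. The coefficients of
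$Q_0\cdots Q_n\tau_S$ are then determinants of matrices whose entries are powers
of distinct variables.
\end{proof}

The embedding just used also shows that $E_*F$ is graded commutative. For any
sequence $S$ of integers greater than $m$, let $\Delta(S)\in V$ be the element
with reduction $Q_0\cdots Q_n(\tau_S)$. It changes sign when two entries are
interchanged, it vanishes for $|S|\leq n$, and
\begin{equation}\label{eq:repeat}
\Delta(k,k,S)=
\begin{cases}
0&\text{if $p$ is odd},\\
t_{k+1}\Delta(S)&\text{if $p=2$}.
\end{cases}
\end{equation}
We use these rules to rewrite any $\Delta(S)$ in terms of strictly increasing
sequences.

\begin{thm}\label{thm:presentation}
At every prime, $E_*F$ is the graded commutative $A$-algebra generated by the
$\Delta(S)$, for strictly increasing $S=(k_1,\ldots,k_r)$ with $k_1>m$ and
$r\geq n+1$, subject to the following relations, in which $0\leq i\leq n$:
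\begin{align}
\Delta(S)&=\delta(S)\qquad(r=n+1),\label{eq:R1}\\
v_i\Delta(S)&=0,\label{eq:R2}\\
\sum_{a=1}^r(-1)^at_{k_a-i}^{p^i}\Delta(S\smallsetminus k_a)&=0
\qquad(r\geq n+2),\label{eq:R3}\\
\Delta(S)\Delta(S')&=\sum_{\substack{J\subset S'\\|J|=n+1}}
\sign(J,S'\smallsetminus J)\,\delta(J)\,\Delta(S,S'\smallsetminus J).
\label{eq:R4}
\end{align}
Here $\sign(J,S'\smallsetminus J)$ is the sign of the shuffle.
\end{thm}
\begin{proof}
By~\eqref{eq:cramer} every term is a torsion element, so the relations can be
checked in $M$. There \eqref{eq:R1} and~\eqref{eq:R2} are clear. Put
$Q=Q_0\cdots Q_n$. Then \eqref{eq:R3} says that $QQ_i\tau_S=0$, and
\eqref{eq:R4} follows from the identities
\[
Q(\tau_S)Q(\tau_{S'})=Q\bigl(\tau_S\,Q(\tau_{S'})\bigr),\qquad
Q(\tau_{S'})=\sum_J\sign(J,S'\smallsetminus J)\,Q(\tau_J)\,
\tau_{S'\smallsetminus J},
\]
both of which come from the Leibniz rule.

Consider the algebra defined by this presentation. By \eqref{eq:R1}
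and~\eqref{eq:R4} it is spanned over $A$ by $1$ and the $\Delta(S)$ with
$|S|\geq n+2$. By \eqref{eq:R2} and~\eqref{eq:R3}, the span of those with
$|S|=n+1+j$ is a quotient of $M_{n+1+j}/\sum_iQ_iM_{n+2+j}$.
Theorem~\ref{thm:koszul}(d) says that $Q$ maps this module isomorphically onto
$\cV_j$. So the algebra maps isomorphically onto
$e(A)\oplus\bigoplus_{j>0}V_j$.
\end{proof}

\begin{ex}
For $m=n$ the torsion class of lowest degree is $\delta(n+1,\ldots,2n+1)$, in
degree $2(p^{n+1}-1)^2/(p-1)$. It is non-zero because the matrix
$(t_{k-i}^{p^i})$ becomes diagonal when all variables except $t_{n+1}$ are set
to zero. For $n=1$ its reduction is $\pm(t_2^{p+1}-t_1^pt_3)$, the class found
in~\cite{BR}.
\end{ex}

\section{$p$-typical curves modulo $p$}\label{sec:curves}

Give $t_k$ and $\tau_k$ \emph{weight} $p^k$. For $n\leq m$ the operations
$Q_0,\ldots,Q_n$ preserve weight on $H_*F$, but the relations $w_k$ need not be
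homogeneous for it. We will replace them by the polynomials
$W_k\in BP_*[b_1,\ldots,b_k]$ defined by
\begin{equation}\label{eq:W}
[p]_G\Bigl(\,\fsum{G}{k\geq1}b_kx^{p^k}\Bigr)=\fsum{G}{k\geq1}W_kx^{p^k}.
\end{equation}
If $b_k$ has degree $2p^k-2$ and weight $p^k$, then so does $W_k$; for the
weight, rescale $x$. Moreover
\begin{equation}\label{eq:Wlinear}
W_k\equiv\sum_{0\leq i<k}v_ib_{k-i}^{p^i}\bmod(v_0,v_1,\ldots)^2.
\end{equation}

In the rest of this section we ignore topological degrees. Fix $K>m$. Let $R$
be a commutative $\Z_{(p)}$-algebra in which every element is a $p$-th power,
and let $G$ be a $p$-typical law over $R$. The truncated $p$-typical curves
without linear term,
\[
c(x)=\fsum{G}{1\leq k\leq K}c_kx^{p^k}\bmod x^{p^K+1},
\]
form a group $\cC$ under $+_G$. We write it additively, so
$pc=[p]_G(c(x))$. The \emph{coordinates} $c_k\in R$ are uniquely determined, and
we call $c$ \emph{short} if $c_k=0$ for $k>m$. For an ideal $\fa$, let
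$\cC(\fa)$ be the subgroup of curves that vanish modulo $\fa$. Each
$\alpha\in R$ gives an endomorphism of $\cC$ by
$(\alpha\cdot c)(x)=c(\alpha x)$. Put $e_k=x^{p^k}\in\cC$.

\begin{lem}\label{lem:linear}
Let $\fa$ be a radical ideal of $R$, possibly $R$ itself. The set
\[
\cZ(\fa)=\{z+pc:z,c\in\cC(\fa),\ z\text{ short}\}
\]
is a subgroup of $\cC$, and $\alpha\cdot\cZ(R)\subset\cZ(\fa)$ for
$\alpha\in\fa$. The operations $\alpha\cdot$ make $\Gamma=\cC/\cZ(R)$ an
$R$-module generated by $e_{m+1},\ldots,e_K$.
\end{lem}
\begin{proof}
We use Cartier's operators $\mathbf V$, $\mathbf F$ and $[\alpha]$ on
$p$-typical curves~\cite[\S16]{Hazewinkel}, where $\mathbf Vc(x)=c(x^p)$ and
$[\alpha]c=\alpha\cdot c$. They satisfy
\[
\mathbf{FV}=p,\qquad
[\alpha+\alpha']=[\alpha]+[\alpha']
+\sum_{r\geq1}\mathbf V^r[\xi_r(\alpha,\alpha')]\mathbf F^r,
\]
where the $\xi_r$ are integral polynomials without constant term. Any $c\in\cC$
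is the truncation of a curve $\mathbf Vc'$. So for $\alpha,\alpha'\in\fa$,
\begin{equation}\label{eq:additive}
(\alpha+\alpha')\cdot c-\alpha\cdot c-\alpha'\cdot c
=p\sum_{r\geq1}\mathbf V^r[\xi_r(\alpha,\alpha')]\mathbf F^{r-1}c'
\in p\,\cC(\fa).
\end{equation}
Elements of $\fa$ have $p$-th roots in $\fa$. The short curves in $\cC(\fa)$
are therefore exactly the sums $\sum_{k\leq m}\alpha_k\cdot e_k$ with
$\alpha_k\in\fa$. By~\eqref{eq:additive} their classes form a subgroup of
$\cC(\fa)/p\,\cC(\fa)$, so $\cZ(\fa)$ is a subgroup. The stated inclusion holds
because rescaling preserves short curves. Taking $\fa=R$
in~\eqref{eq:additive} shows that $\cC/p\,\cC$ is an $R$-module. It is generated
by $e_1,\ldots,e_K$, and $\Gamma$ is its quotient by $e_1,\ldots,e_m$.
\end{proof}

We will bound the annihilator of $\Gamma$ with the next lemma.

\begin{lem}\label{lem:BRim}
Let $\mathcal P=R[Y_0,\ldots,Y_m]$, with $R$ in degree zero and the $Y_i$ in
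positive rational degrees. Let $\Phi\colon\mathcal P^K\to\mathcal P^{K-m}$ be a
matrix whose $j$-th column has entries homogeneous of degree $\lambda_j>0$.
Suppose that $\Phi$ becomes surjective under every homomorphism from
$\mathcal P$ to a field which does not kill all the $Y_i$. Then $\Phi$ is
surjective in all degrees $\geq\sum_j\lambda_j$.
\end{lem}
\begin{proof}
Each homogeneous part of the cokernel is a finitely generated $R$-module, so we
may pass to residue fields and assume that $R$ is a field. The cokernel then has
finite length, and the ideal of maximal minors has grade $m+1=K-(K-m)+1$. For
this grade the Buchsbaum--Rim complex is a free resolution of the
cokernel~\cite[Theorem~A2.10]{Eisenbud}. If $L_1$ and $L_0$ are the source and
target of $\Phi$, its remaining terms are
\[
L_i=\Lambda^{K-m+i-1}L_1\otimes(\mathrm{Sym}^{i-2}L_0)^*\otimes
\Lambda^{K-m}L_0^*\qquad(2\leq i\leq m+1).
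\]
The generators of $L_0$ have degree zero and those of $L_1$ have degrees
$\lambda_j$. So all the $L_i$ are generated in degrees $\leq\sum\lambda_j$. On
the other hand, $\Tor^{\mathcal P}_{m+1}(\operatorname{coker}\Phi,R)$ is the
socle of the cokernel, with degrees raised by $\sum\deg Y_i$. Hence the top
degree of the cokernel is less than $\sum\lambda_j$.
\end{proof}

Over the coefficient ring of a form of $\BP{r}$, the $p$-typical law $G'$
satisfies
\begin{equation}\label{eq:pseries}
[p]_{G'}(x)=\fsum{G'}{0\leq i\leq r}v_ix^{p^i}
\;+_{G'}\;\fsum{G'}{\mu}c_\mu\,\mu\,x^{p^{i(\mu)}},\qquad c_\mu\in\Z_{(p)},
\end{equation}
where $\mu$ runs over the monomials in $v_1,\ldots,v_r$ of degree
$2p^{i(\mu)}-2$ for some $i(\mu)>r$. To obtain this expansion, formally subtract
the first sum, and then repeatedly subtract the terms of the leading
coefficient, one monomial at a time. Each $\mu=\prod v_l^{n_l}$ has at least two
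factors, so
\begin{equation}\label{eq:excess}
\sum_ln_lp^l=p^{i(\mu)}-1+\sum_ln_l>p^{i(\mu)}.
\end{equation}

\begin{prop}\label{prop:key}
Let $G'$ be a law over $R$ induced from that of a form of $\BP{r}$ with
$r\leq m$. Suppose that the images $u_0=p,u_1,\ldots,u_r$ of $v_0,\ldots,v_r$
lie in a radical ideal $\fa$. If $\gamma\colon G'\to G$ is a strict isomorphism
of the shape~\eqref{eq:gamma}, then
\[
\gamma([p]_{G'}(x))-_Gu_0x\in\cZ(\fa).
\]
\end{prop}
\begin{proof}
Put $L=K+m$. Choose $y_i\in\fa$ with $y_i^{p^L}=u_i$ for $i\leq r$, and put
$y_i=0$ for $r<i\leq m$. Assign degrees to formal monomials in the $y_i$ by
$\deg y_i=p^{i-L}$. Let $\fy_{\geq d}$ and $\fy_{>d}$ be the ideals of $R$
generated by the monomials of degree $\geq d$ and $>d$ respectively.

Let $e'_k=\gamma(x^{p^k})\in\cC$. Then $e'_k=\sum_{l\geq k}q_{lk}\cdot e_l$
with $q_{lk}\in R$ and $q_{kk}=1$. Expand
$pe'_j=\gamma([p]_{G'}(x^{p^j}))$ by~\eqref{eq:pseries}. For $1\leq j\leq K$
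this gives the relation
\begin{equation}\label{eq:relation}
\sum_{i=0}^my_i^{p^{L-i-j}}\cdot e'_{i+j}
+\sum_\mu c_{\mu,j}\,\mu(y)^{p^{L-i(\mu)-j}}\cdot e'_{i(\mu)+j}=0
\end{equation}
in $\Gamma$. Here $c_{\mu,j}$ is a $p^{i(\mu)+j}$-th root of $c_\mu$, and terms
with index greater than $K$ are omitted. The monomials in the first sum have
degree $p^{-j}$. By~\eqref{eq:excess}, those in the second have larger degree.

We first show that $\fy_{\geq d}\Gamma=0$ for large $d$. Let $\mathfrak q$ be a
prime ideal which does not contain all the $y_i$, and let $h\leq r$ be minimal
with $y_h\notin\mathfrak q$. Over the residue field of $\mathfrak q$, the
relations~\eqref{eq:relation} for $j=K-h,\ldots,1$ successively kill
$e'_K,\ldots,e'_{h+1}$. They therefore kill $e_{m+1},\ldots,e_K$. So the
finitely generated module $\Gamma$ is supported where all the $y_i$ vanish, and
a power of each $y_i$ annihilates it.

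Next put $\vartheta=\sum_{j=1}^Kp^{-j}$. We claim that
\begin{equation}\label{eq:annihilate}
\fy_{\geq\vartheta}\Gamma=0.
\end{equation}
Give the indeterminate $Y_i$ degree $p^{i-L}$, and define $\Phi$ as a composite
of three matrices over $R[Y_0,\ldots,Y_m]$. The first is the $K\times K$ matrix
with $Y_i^{p^{L-i-j}}$ in position $(i+j,j)$ and zeros elsewhere. The second is
the unitriangular matrix $(q_{lk})$. The third is the projection onto the last
$K-m$ coordinates. Over a field in which $Y_h$ is the first non-zero variable,
the image of the first matrix is the span of the basis vectors of index greater
than $h$. The second matrix preserves this span, and $h\leq m$, so $\Phi$ is
surjective there. Thus Lemma~\ref{lem:BRim} applies with $\lambda_j=p^{-j}$.

Let $\nu$ be a monomial of degree $d\geq\vartheta$ and let $m<k\leq K$. By the
lemma, $\nu$ times the basis vector of index $k$ equals
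$\Phi(g_1,\ldots,g_K)$, with $g_j$ homogeneous of degree $d-p^{-j}$.
Substituting $y_i$ for $Y_i$ and using~\eqref{eq:relation}, we find in $\Gamma$
that
\[
\nu(y)\cdot e_k=\sum_jg_j(y)\sum_iy_i^{p^{L-i-j}}\cdot e'_{i+j}
\in\fy_{>d}\Gamma.
\]
So $\fy_{\geq d}\Gamma=\fy_{>d}\Gamma$ whenever $d\geq\vartheta$. All degrees
lie in $p^{-L}\Z$, and these submodules vanish for large $d$. This
proves~\eqref{eq:annihilate}.

A monomial $\nu$ of degree at least $1$ can be written as $y_i\nu'$ with
\[
\deg\nu'\geq1-p^{m-L}=1-p^{-K}\geq\vartheta.
\]
The last inequality holds for every prime and is an equality for $p=2$. By
\eqref{eq:annihilate} and Lemma~\ref{lem:linear},
$\nu\cdot\cC\subset y_i\cdot\cZ(R)\subset\cZ(\fa)$. Finally,
\eqref{eq:pseries} expresses the curve in the statement as
\[
y_0^{p^L}\cdot(\gamma(x)-_Gx)+\sum_{i=1}^ry_i^{p^{L-i}}\cdot e'_i
+\sum_{i(\mu)\leq K}\mu(y)^{p^{L-i(\mu)}}\cdot\gamma(c_\mu x^{p^{i(\mu)}}).
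\]
Each term is an element of $\cC$ rescaled by a monomial of degree at least $1$,
so the sum lies in~$\cZ(\fa)$.
\end{proof}

We now choose $R$. Since $A$ is countable, we can adjoin roots one at a time to
obtain a ring
\begin{equation}\label{eq:R}
R=A[z_1,z_2,\ldots]/(z_i^p-a_i:i\geq1),\qquad a_i\in A[z_1,\ldots,z_{i-1}],
\end{equation}
in which every element is a $p$-th power. The reduction $A\to P$ extends
uniquely to a ring map
\[
\pi\colon R\lra P^{1/p^\infty}=\F_p[t_k^{1/p^\infty}:k\geq1].
\]
Its image contains $P$ and is closed under taking $p$-th roots, so $\pi$ is
surjective.

\begin{thm}\label{thm:straighten}
Suppose that $n\leq m<K$. There are $t'_1,\ldots,t'_K\in R$ such that
$\pi(t'_k)=t_k$ for all $k$ and $W_k(t'_1,\ldots,t'_k)=0$ for $m<k\leq K$.
\end{thm}
\begin{proof}
The left and right units $BP_*\to A$ factor through $E_*$ and $F_*$
respectively. Let $G$ and $G'$ be the resulting laws over $R$, with the
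isomorphism $\gamma$ of~\eqref{eq:gamma}. The prime ideal $\fa=\ker\pi$ contains
the images of all the $v_i$ under both units. The curve
$\mathbf t=\gamma(x)-_Gx$ has coordinates $t_k$, and
\[
p\,\mathbf t=\bigl(\gamma([p]_{G'}(x))-_Gv_0x\bigr)
-\bigl([p]_G(x)-_Gv_0x\bigr).
\]
Both terms lie in $\cZ(\fa)$, by Proposition~\ref{prop:key} applied to $\gamma$
and to the identity of $G$. So $p(\mathbf t-c)$ is short for some
$c\in\cC(\fa)$. By~\eqref{eq:W}, the coordinates $t'_k$ of $\mathbf t-c$ have
the required properties.
\end{proof}

\section{A splitting of $E\wedge F$}\label{sec:split}

The periodic Thom spectrum $MUP=\bigvee_{j\in\Z}\Sigma^{2j}MU$ is a
$\Z$-graded commutative $MU$-algebra with homotopy $MU_*[\beta^{\pm1}]$, where
$|\beta|=2$. Restricting to the non-negative multiples of $p^k-1$ gives a
commutative $MU$-algebra $MU[b_k]$, which we grade so that $b_k$ has weight
$p^k$. For $K>m$ put
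\[
D=MU[b_1]\wedge_{MU}\cdots\wedge_{MU}MU[b_K],\qquad
B^K=D/W_{m+1}\wedge_D\cdots\wedge_DD/W_K.
\]
As $W_k$ is homogeneous, $B^K$ is graded by weight. Let $B_m(j)$ be its
$MU$-module summand of weight $pj$, which is independent of $K$ once
$p^K\geq pj$. It is a finite $MU$-module, with one cell for each monomial
\[
b^\alpha\,\sigma W_S
=b_1^{\alpha_1}\cdots b_K^{\alpha_K}\,\sigma W_{k_1}\cdots\sigma W_{k_r}
\qquad(m<k_1<\cdots<k_r)
\]
of weight $pj$, and these monomials form a basis of
$\pi_*(H\wedge_{MU}B_m(j))$. In particular $B_m(0)=MU$. By (Q2)
and~\eqref{eq:Wlinear},
\begin{equation}\label{eq:QW}
Q_i(\sigma W_k)=b_{k-i}^{p^i}\qquad(i<k).
\end{equation}
The substitution $b_{k+1}\mapsto t_k$, $\sigma W_{k+1}\mapsto\tau_k$, with
$t_0=1$, thus identifies $\pi_*(H\wedge_{MU}B_m(j))$ as a module over the $Q_i$
with the $2(p-1)j$-fold suspension of a Brown--Gitler module. This is the span
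of the monomials of weight at most $j$ in $H_*\BP{m-1}$, where $\BP{-1}=H$.

\begin{thm}\label{thm:split}
For every prime and all $0\leq n\leq m$ there is an equivalence of $E$-modules
\[
\bigvee_{j\geq0}E\wedge_{MU}B_m(j)\xrightarrow{\;\simeq\;}E\wedge F
\]
which on $\pi_*(H\wedge_E-)$ sends $b^\alpha\sigma W_S$ to $t^\alpha\tau_S$.
\end{thm}
\begin{proof}
It is enough to construct, for each $K$, an $MU$-module map
$f\colon B^K\to E\wedge F$ whose extension $H\wedge_{MU}B^K\to H\wedge F$ has
the stated effect on homotopy. Indeed, we then choose a large $K$ for each $j$,
restrict $f$ to $B_m(j)$ and extend $E$-linearly. The cofibre of the sum of
these maps is a connective $E$-module of finite type which is killed by
$H\wedge_E-$. By Nakayama's lemma it has no lowest non-zero homotopy group.

\emph{Step 1: realizing the extension $R$.}
Put $R_*=R[\beta^{\pm1}]$ with $R$ in degree zero, and make it a graded
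$A$-algebra by $a\mapsto a\beta^{|a|/2}$. In the same way
$P'=P^{1/p^\infty}[\beta^{\pm1}]$ is a graded $P$-algebra. It is free over $P$
on a basis of even degree elements which includes $1$. We have a surjection
$\pi\colon R_*\to P'$ of graded $A$-algebras. Replace the elements $t'_k$ of
Theorem~\ref{thm:straighten} by $t'_k\beta^{p^k-1}$. The conclusions of that
theorem then hold in $R_*$, by homogeneity of the $W_k$.

Let $T=MU\wedge MU$, an $MU$-algebra through the left factor, and form the even
commutative $T$-algebra
\[
U=(T\wedge_{MU}D\wedge_{MU}MUP)\wedge
\Sigma^\infty_+\Bigl(\bigoplus_{i\geq1}\mathbb N\Bigr),\qquad
U_*=T_*[b_1,\ldots,b_K,\beta^{\pm1},z_1,z_2,\ldots].
\]
The map $T_*\to A$ is onto. So we can lift the $a_i$ of~\eqref{eq:R} to elements
$\tilde a_i\in T_*[\beta^{\pm1},z_1,\ldots,z_{i-1}]$ of degree zero, and the
$t'_k$ to homogeneous elements
$\tilde t_k\in T_*[\beta^{\pm1},z_1,z_2,\ldots]$. The monic polynomials
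$z_i^p-\tilde a_i$ and $b_k-\tilde t_k$ form a regular sequence in $U_*$. Let
$T'$ be the quotient of $U$ by this sequence, with an associative $U$-algebra
structure~\cite{Angeltveit,HW}. Then $T'_*$ is free over $T_*$, so $T'$ is a
free $T$-module, and $A\otimes_{T_*}T'_*=R_*$. There is a map of $U$-algebras
\[
N=(E\wedge F)\wedge_TT'\lra\bar N=(H\wedge F)\wedge_TT',
\]
and we have $N_*=E_*F\otimes_AR_*$ and $\bar N_*=H_*F\otimes_AR_*$. For an
$MU$-module map $g\colon X\to N$, write
\[
g_H\colon\pi_*(H\wedge_{MU}X)\lra\bar N_*
\xrightarrow{\;1\otimes\pi\;}H_*F\otimes_PP'
\]
for the map obtained from the pairing $H\wedge_{MU}E\to H$. By (Q1) it commutes
with $Q_0,\ldots,Q_n$, which act $P'$-linearly on the target.

\emph{Step 2: a map from $B^K$ to $N$.}
The unit $D\to N$ sends $b_k$ to $t'_k$, so it kills $W_k$ for $m<k\leq K$. It
therefore extends to $D$-module maps $g^k\colon D/W_k\to N$. For $i\leq n$ we
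have $i<k$, so \eqref{eq:QW} and~\eqref{eq:Qtau} give
\[
Q_i\,g^k_H(\sigma W_k)=t_{k-i}^{p^i}\otimes1=Q_i(\tau_k\otimes1).
\]
Thus $g^k_H(\sigma W_k)-\tau_k\otimes1$ is killed by $Q_0,\ldots,Q_n$. It has
odd degree, and $P'$ is even and free over $P$. By
Theorem~\ref{thm:koszul}(c) it lies in $\cV\otimes_PP'$. By
Theorem~\ref{thm:torsion}(b) and the surjectivity of $\pi$, it is the image of
an element of $N_{2p^k-1}$. Altering $g^k$ on the top cell of $D/W_k$ by this
element, with the appropriate sign, we arrange that
$g^k_H(\sigma W_k)=\tau_k\otimes1$.

Multiply the maps $g^{m+1},\ldots,g^K$ in the $D$-algebra $N$ to obtain
$g\colon B^K\to N$. Since $N\to\bar N$ and $1\otimes\pi$ are multiplicative,
\[
g_H(b^\alpha\sigma W_S)=t^\alpha\tau_S\otimes1.
\]

\emph{Step 3: returning to $E\wedge F$.}
Choose a graded $P$-linear map $\bar\rho\colon P'\to P$ with $\bar\rho(1)=1$.
As $T'_*$ is free, the composite $T'_*\to P'\to P$ lifts through the surjection
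$T_*\to P$, and the lift is realized by a $T$-module map $\rho\colon T'\to T$.
This induces an $E$-module map $N\to E\wedge F$. The corresponding map
$\bar N\to H\wedge F$ is $1\otimes\bar\rho\pi$ on homotopy. So
$f=(1\wedge\rho)\circ g$ has the required effect.
\end{proof}

Applying the theorem repeatedly splits the higher smash powers, and in
particular all the terms of the cosimplicial $E$-based Adams resolution of the
sphere.

\begin{cor}\label{cor:powers}
If $F_a$ is a form of $\BP{m_a}$ with $m_a\geq n$ for $1\leq a\leq r$, there is
an equivalence of $E$-modules
\[
E\wedge F_1\wedge\cdots\wedge F_r\simeq\bigvee_{j_1,\ldots,j_r\geq0}
E\wedge_{MU}B_{m_1}(j_1)\wedge_{MU}\cdots\wedge_{MU}B_{m_r}(j_r).
\]
\end{cor}

\begin{cor}\label{cor:forms}
At every prime and for every $n$, any two forms of $\BP{n}$ are equivalent as
$p$-local spectra.
\end{cor}
\begin{proof}
Take $m=n$, and compose $F\to E\wedge F$ with the projection onto
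$E\wedge_{MU}B_n(0)=E$. The other summands have no homotopy in degree zero, so
this map is an isomorphism on $\pi_0$ and hence on $H^0$. Both cohomologies are
isomorphic to the cyclic module $\mathcal A/\!/\Lambda(Q_0,\ldots,Q_n)$, so it
is an isomorphism on $H^*$. Both spectra are connective of finite type, so it is
an equivalence.
\end{proof}

The stronger assertion that cohomology alone determines $\BP{n}$ was studied
after $p$-completion by Angeltveit and Lind~\cite{AL}. Lee~\cite{Lee} proved it
$p$-locally for odd $p$, and for $p=2$ with $n\leq3$, so
Corollary~\ref{cor:forms} is known in those cases.

\subsection*{Summary}
For forms $E$ of $\BP{n}$ and $F$ of $\BP{m}$ at any prime, we have shown the
following.
\begin{itemize}
\item The torsion in $E_*F$ is killed by $(p,v_1,\ldots,v_n)$ and is isomorphic
to $Q_0\cdots Q_nH_*F$. The Adams and K\"unneth spectral sequences both
collapse.
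\item The ring $E_*F$ has the presentation \eqref{eq:R1}--\eqref{eq:R4}. For odd
$p$ it is the homology of the Koszul complex. For $p=2$ the
rule~\eqref{eq:repeat} accounts for all multiplicative extensions.
\item For $n\leq m$, the weight decomposition of $H_*F$ is realized by a
splitting of $E\wedge F$ into finite $E$-modules.
\end{itemize}
We have not shown that the summands are of the form $E\wedge X$ for finite
spectra $X$, as they are in the splittings of Kane and Tatum. In particular, our
results do not decide whether Brown--Gitler spectra exist at all heights.

\end{document}
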